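\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ddc}{dd^c}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}

\title{Collapsing of K\"ahler-Einstein metrics with small cone angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $D$ be a simple normal crossing anticanonical divisor with $r<n$ proportional components on a Fano $n$-fold. Under a numerical condition which is sharp up to its equality case, we show that K\"ahler-Einstein metrics with small cone angles along $D$ exist and converge in the Gromov-Hausdorff topology as the angles tend to zero. The limit is homeomorphic to a closed $r$-simplex, and its metric solves an explicit real Monge-Amp\`ere equation. For $r=1$ the convergence is a theorem of Biquard and Guenancia. The proof rests on a uniform integrability estimate and on the study of superharmonic functions on the limit.
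\end{abstract}

\maketitle

\noindent {\bf Classification AMS 2020}: 32Q20, 32U15, 53C23, 35J96.

\smallskip
\noindent {\bf Keywords:} K\"ahler-Einstein metric, cone singularity, collapsing, Gromov-Hausdorff topology, optimal transport.

\section{Introduction}

A bound on the entropy of the volume form makes a family of K\"ahler metrics precompact in the Gromov-Hausdorff topology. This was discovered in \cite{GPSS}. Nguyen and Vu \cite{NV} extended it to big cohomology classes, with applications to klt pairs whose boundary varies, and showed that the essential input is an integrability estimate for quasi-plurisubharmonic functions. The next problem is to identify the limits. For a fixed klt space, with an $L^p$ density and a lower Ricci bound, the resulting metric space is the variety itself \cite{GSS}. We are interested in the case where a klt pair tends to a log Calabi-Yau pair which is not klt. Then the entropy blows up and the metrics collapse.

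The basic example, put forward by Donaldson \cite{Don}, is that of K\"ahler-Einstein metrics on a Fano manifold with cone angle tending to zero along an anticanonical divisor. If the divisor is smooth, these metrics exist by \cite{Ber}, and Biquard and Guenancia \cite{BG} proved that they converge to an interval. Their proof glues the Tian-Yau metric to a metric given by an ordinary differential equation. For a divisor with several components, the model is instead a degenerate Monge-Amp\`ere equation on a domain with corners. We determine the limit in this case without any gluing.

Let $X$ be a Fano manifold of dimension $n$. Let $D=D_1+\dots+D_r\in|-K_X|$ be a simple normal crossing divisor such that
\[1\le r\le n-1,\qquad c_1(D_i)=d_i\,c_1(X)\quad\text{with } d_i>0 .\]
Fix positive numbers $a_1,\dots,a_r$ with sum $1$. For small $\beta>0$ we look for a K\"ahler metric $\omega_\beta$ on $X\setminus D$ such that
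\begin{equation}\label{KE}
\Ric(\omega_\beta)=\omega_\beta,\qquad \omega_\beta \text{ has cone angle } 2\pi\beta a_i/d_i \text{ along } D_i .
\end{equation}
Its class is $2\pi\beta c_1(X)$, and the angles are equal when $a_i=d_i$. Let $d_\beta$ be its distance on $X$ and $\mu_\beta$ its volume form, normalized to have mass $1$. We put
\[\Sigma:=(0,\infty)^r,\qquad \ell(y):=1-\sum y_i,\qquad P:=\{y\in\R^r: y_i\ge0,\ \ell(y)\ge 0\},\]
and denote by $P^\circ$ the interior of the simplex $P$. Consider, for a convex function $U$ on $\Sigma$, the problem
\begin{equation}\label{RMA}
\frac{n!}{(n-r)!}\,\ell(-\nabla U)^{n-r}\det D^2U=e^{-U-a\cdot x},\qquad -\nabla U(\Sigma)=P^\circ .
\end{equation}
Our main result reads as follows.

\begin{theorem}\label{main}
Assume that $a_i>\frac1{n+1}$ for every $i$.
\begin{itemize}
\item[(i)] Equation \eqref{KE} has a unique solution for all small $\beta$, and \eqref{RMA} has a unique smooth convex solution $U$.
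\item[(ii)] As $\beta\to0$, the spaces $(X,d_\beta,\mu_\beta)$ converge in the measured Gromov-Hausdorff topology to the completion $\widehat\Sigma$ of $\Sigma$ for the metric and measure
\[g:=\tfrac12\sum U_{jk}\,dx_jdx_k,\qquad \rho:=e^{-U-a\cdot x}dx .\]
\item[(iii)] The map $-\nabla U$ extends to a homeomorphism from $\widehat\Sigma$ onto the closed simplex $P$, and $\widehat\Sigma$ has Hausdorff dimension $r$.
\end{itemize}
If $a_i<\frac1{n+1}$ for some $i$, then \eqref{KE} has no solution with angles less than $2\pi$.
\end{theorem}

The limit depends only on $n$ and $a$. No stability of $X$ is assumed.

We can also describe the directions which collapse. The manifold $Y:=D_1\cap\dots\cap D_r$ is connected and has trivial canonical bundle. By Yau's theorem and the extension of K\"ahler forms from submanifolds \cite{CGZ}, there is a K\"ahler form $\theta\in2\pi c_1(X)$ whose restriction to $Y$ is Ricci-flat. Endow $\mathcal O(D_i)$ with a metric of curvature $d_i\theta$ for which the canonical section $s_i$ has norm less than $1$. Put
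\[t_i:=-d_i^{-1}\log|s_i|^2,\qquad x:=\beta t:X\setminus D\to\Sigma .\]
We write $\ddc=i\partial\bar\partial$, so that $\ddc t_i=\theta$ on $X\setminus D$.

\begin{theorem}\label{tensor}
Under the hypothesis of Theorem \ref{main}, let $\omega_U:=\beta\theta+\ddc(U\circ x)$. For every compact set $K\subset\Sigma$,
\[\lim_{\beta\to0}\ \beta^{-n}\int_{\{x\in K\}}|\omega_\beta-\omega_U|_{\omega_U}\,\omega_U^n=0 .\]
\end{theorem}

By the theorem of Kobayashi-Ochiai, a Fano manifold which is neither a projective space nor a quadric has index at most $n-1$. Hence we get the following consequence.

\begin{corollary}
Let $X$ be a Fano manifold of Picard number one, other than a projective space or a quadric. Let $D$ be any simple normal crossing anticanonical divisor, with $r$ components. Then K\"ahler-Einstein metrics with angle $2\pi\beta$ along $D$ exist for small $\beta$, and they converge to an $r$-simplex as $\beta\to0$. The same holds on $\mathbb P^n$, $n\ge2$, if no component of $D$ is a hyperplane.
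\end{corollary}

Our results stop short of the general small angle problem. We do not treat non-proportional components, the case $r\ge n$, or the equality $a_i=\frac1{n+1}$. Nor do we study rescaled limits, which for $r=1$ are also determined in \cite{BG}.

Let us explain the proof and what it borrows. The form $\omega_U$ is the generalized Calabi ansatz of Collins and Li \cite{CL}. Li \cite{Li2} used it, together with optimal transport and his uniform Skoda inequality \cite{Li1}, to obtain the convergence of potentials for certain Calabi-Yau degenerations. Our Section \ref{sec-conv} follows a similar path. In positive curvature we need an integrability estimate with the sharp constant $\frac1{n+1}$, which is proved in Section \ref{sec-psh}. The uniqueness for \eqref{RMA} uses Pr\'ekopa's theorem as in \cite{BB}.

These steps describe the metrics only over compact subsets of $\Sigma$. The main difficulty is that the remaining region could create shortcuts or pinch the boundary of $P$. We have no boundary estimates for $\omega_\beta$ or for $D^2U$. We show instead that the coordinates of $-\nabla U$, and the heights of $U$ above its supporting planes, are superharmonic up to a constant on every limit space. The weak Harnack inequality then forces each small metric ball to fill a definite part of its convex hull in $P$, and this excludes pinching. The comparison of balls with convex sets is in the spirit of \cite{CG}.

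\section{Uniform estimates for quasi-plurisubharmonic functions}\label{sec-psh}

We write $|x|=\sum|x_i|$, and inequalities between vectors are understood componentwise. Constants $C,c>0$ are independent of $\beta\in(0,1]$. Let $\Omega$ be a holomorphic volume form on $X\setminus D$ with simple poles along $D$, and let $V:=\int_X\theta^n$.

Let $N\to Y$ be the product of the unit circle bundles of the $\mathcal O(D_i)|_Y$. It is compact and connected. Let $dn$ be the torus-invariant probability measure on $N$ lying over a multiple of $\theta^{n-r}$. For $T$ large, a smooth retraction onto $Y$ and the sections $s_i$ give a diffeomorphism
\begin{equation}\label{prod}
\{\min t_i\ge T\}\setminus D\simeq[T,\infty)^r\times N
\end{equation}
with first component $t$. In coordinates where $D_i=\{z_i=0\}$, use the coframe $dz_1/z_1,\dots,dz_r/z_r,dz_{r+1},\dots,dz_n$. Up to errors $O(e^{-c\min t_i})$, the form $\theta$ is the pull-back of $\theta|_Y$, and $d^ct_i$ is a constant multiple of a connection form on the $i$-th circle bundle. As $\theta|_Y$ is Ricci-flat, a constant multiple $\lambda$ of $i^{n^2}\Omega\wedge\overline\Omega$ satisfies, with the same errors,
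\begin{equation}\label{vol}
\lambda\approx dt\,dn\approx V^{-1}\theta^{n-r}\wedge\bigwedge_j i\partial t_j\wedge\bar\partial t_j .
\end{equation}
The last constant is correct because $\int_Y\theta^{n-r}=V\prod(d_j/2\pi)$, while the $j$-th circle contributes $2\pi/d_j$. We put $\lambda_\beta:=\beta^r\lambda$.

For a $\beta\theta$-psh function $\varphi$, let $E(\varphi)$ be its Monge-Amp\`ere energy, normalized by $E(0)=0$ and $E(\varphi+1)=E(\varphi)+1$. For $\xi\in\overline\Sigma$ we define
\[M_\varphi(\xi):=\sup\{\varphi(z):\beta t(z)\ge\xi\}.\]
Clearly $\varphi\le M_\varphi\circ x$ and $M_\varphi(0)=\sup_X\varphi$.

\begin{theorem}\label{skoda}
There is a constant $\alpha>0$ such that for every $\beta\theta$-psh function $\varphi$:
\begin{itemize}
\item[(i)] $|M_\varphi(\xi)-M_\varphi(\xi')|\le|\xi-\xi'|$;
\item[(ii)] $M_\varphi(\xi)\ge E(\varphi)-\frac{|\xi|}{n+1}-C\beta$;
\item[(iii)] for every cube $Q\subset\overline\Sigma$ of side $\beta$,
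\[\int_{\{x\in Q\}}e^{\alpha(M_\varphi\circ x-\varphi)/\beta}\,d\lambda_\beta\le C\beta^r .\]
\end{itemize}
\end{theorem}

\begin{proof}
By scaling we can assume $\beta=1$. Write $M=M_\varphi$ and consider the continuous $\theta$-psh function
\[g_\xi:=\max(0,\xi_1-t_1,\dots,\xi_r-t_r).\]
Outside $\{t\ge\xi\}$, a local potential of $\theta+\ddc g_\xi$ is the maximum of at most $r$ pluriharmonic functions. Hence $(\theta+\ddc g_\xi)^n$ is carried by $\{t\ge\xi\}$. The domination principle gives
\begin{equation}\label{dom}
\varphi\le M(\xi)+g_\xi\quad\text{on }X ,
\end{equation}
which implies (i).

Take $k$ sufficiently divisible. The $s_i^{k/d_i}$ are sections of $-kK_X$. Choose further sections $\sigma_0,\dots,\sigma_{n-r}$ without common zero on $Y$. These $n+1$ sections define a finite map $X\to\mathbb P^n$. Put
\[v_\xi:=\frac1k\log\Big(\sum e^{k(\xi_i-t_i)}+\sum|\sigma_j|^2\Big).\]
Then $|v_\xi-g_\xi|\le C$, and $k(\theta+\ddc v_\xi)$ is the pull-back of the Fubini-Study form by this map followed by a diagonal automorphism. So $\partial E(v_\xi)/\partial\xi_i$ is the mean of $|w_i|^2/\sum_j|w_j|^2$ over $\mathbb P^n$, which is $\frac1{n+1}$. Therefore
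\begin{equation}\label{energy}
\Big|E(g_\xi)-\frac{|\xi|}{n+1}\Big|\le C .
\end{equation}
Since $E$ is increasing, (ii) follows from \eqref{dom}.

For (iii), endow $X\setminus D$ with the metric $\theta+\sum i\partial t_j\wedge\bar\partial t_j$. Logarithmic coordinates give charts of uniform size in which this metric is uniformly Euclidean, $\lambda$ is comparable to Lebesgue measure, $t$ is uniformly Lipschitz and $\theta$ has a uniformly bounded potential. Moreover
\begin{equation}\label{qi}
\mathrm{dist}(z,z')\le C(1+|t(z)-t(z')|).
\end{equation}
In the region \eqref{prod} this holds because $N$ is connected. Any other point is at bounded distance from that region. Indeed, it lies near a fixed compact part of one of the open strata $\bigcap_{j\in J}D_j\setminus\bigcup_{i\notin J}D_i$. This stratum is connected, so we can move along it towards $Y$, keeping $t_j$ fixed and large for $j\in J$.

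Let $\xi$ be a vertex of $Q$ and $\xi':=\xi+(T,\dots,T)$. The supremum $M(\xi')$ is attained in one of finitely many coordinate polydiscs centered on $Y$. Apply the maximum principle in the variables $z_1,\dots,z_r$ on the polydisc $|z_i|^2\le Ce^{-d_i\xi'_i}$. Together with (i), it yields a point $z_\xi$ with
\[|t(z_\xi)-\xi|\le C,\qquad\varphi(z_\xi)\ge M(\xi)-C.\]
By \eqref{qi}, the set $\{t\in Q\}$ lies in a ball of fixed radius around $z_\xi$. By (i), we have $\varphi\le M(\xi)+C$ on the ball of twice this radius. Skoda's uniform integrability theorem, applied along chains of boundedly many charts, gives $\int_{\{t\in Q\}}e^{\alpha(M(\xi)-\varphi)}d\lambda\le C$. This proves (iii).
\end{proof}

Summing (iii) over cubes, we obtain for every $\delta>0$
\begin{equation}\label{global}
\int_X e^{\alpha(M_\varphi\circ x-\varphi)/\beta}\,e^{-\delta|x|}\,d\lambda_\beta\le C_\delta .
\end{equation}
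By (iii) and \eqref{vol}, we also have $x_*\lambda_\beta\to dx$ weakly on $\overline\Sigma$.

Writing $\omega_\beta=\beta\theta+\ddc\varphi_\beta$, equation \eqref{KE} becomes
\begin{equation}\label{CMA}
\mu_\beta=\frac{\omega_\beta^n}{\beta^nV}=e^{-\varphi_\beta-a\cdot x}\lambda_\beta .
\end{equation}
Up to constants, its solutions are the minimizers of the Ding functional
\[\mathcal D(\varphi):=-E(\varphi)-\log\int_Xe^{-\varphi-a\cdot x}d\lambda_\beta .\]
If $\mathcal D$ is proper, there is a unique solution, and it is continuous \cite{BBEGZ}. The associated metric has cone singularities \cite{GP}.

\begin{corollary}\label{exist}
If $2\delta:=\min a_i-\frac1{n+1}>0$, then \eqref{CMA} has a unique solution for small $\beta$, and $M_\beta:=M_{\varphi_\beta}$ satisfies
\begin{equation}\label{tight}
-C-\frac{|\xi|}{n+1}\le M_\beta(\xi)\le C .
\end{equation}
If $\delta<0$, there is no solution.
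\end{corollary}

\begin{proof}
Let $\delta>0$ and $\sup_X\varphi=0$. Combining the bound $M_\varphi(\xi)\ge-|\xi|$ with Theorem \ref{skoda} (ii), we get
\[M_\varphi(\xi)+a\cdot\xi\ge(1-\delta)E(\varphi)+\delta|\xi|-C.\]
For $\beta\le\alpha$, \eqref{global} then gives $\mathcal D(\varphi)\ge-\delta E(\varphi)-C$. So $\mathcal D$ is proper. Since $\mathcal D(0)\le C$, the minimizer with supremum $0$ has $E\ge-C$, and the integral in $\mathcal D$ lies between $c$ and $C$. Thus it differs from $\varphi_\beta$ by a bounded constant, and \eqref{tight} follows.

If $a_i<\frac1{n+1}$, fix $\beta$ and take $\varphi=\beta g_{se_i}$. This function vanishes on $\{t_i\ge s\}$. By \eqref{energy}, we get $\mathcal D(\varphi)\le\beta s(a_i-\frac1{n+1})+O(1)$, which tends to $-\infty$ as $s\to\infty$.
\end{proof}

From now on we assume $\delta>0$.

\section{The real Monge-Amp\`ere equation}

Let $\sigma:=\frac{n!}{(n-r)!}\ell^{n-r}dy$, a probability measure on $P$. Equation \eqref{RMA} says that $-\nabla U$ sends $e^{-U-a\cdot x}dx$ to $\sigma$.

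We use the following form of Caffarelli's regularity theory \cite{FJ}. Suppose that two absolutely continuous probability measures have convex supports and are locally doubling, meaning doubling on ellipsoids of bounded size centered in a bounded part of the support. Then the Brenier map between them is a homeomorphism between the interiors of the supports.

\begin{lemma}\label{OT}
Let $e^{-\psi}dx$ be a probability measure on $\Sigma$, where $\psi$ is Lipschitz and $\psi\ge c|x|-C$. There is a function $U\in C^2(\Sigma)$ with $D^2U>0$, unique up to a constant, such that $-\nabla U$ is a diffeomorphism onto $P^\circ$ sending $e^{-\psi}dx$ to $\sigma$. The convex function
\[u(y):=\sup_{x\in\Sigma}(-x\cdot y-U(x))\]
is $\gamma$-H\"older on $P$ for every $\gamma<1$, and $U(x)=\max_{y\in P}(-x\cdot y-u(y))$ is bounded on $\Sigma$.
\end{lemma}

\begin{proof}
Both measures are locally doubling. So the Brenier potential is a strictly convex Alexandrov solution of a Monge-Amp\`ere equation whose right-hand side is locally bounded above and below. Caffarelli's interior estimates give local $C^{1,\epsilon}$ and then $C^{2,\epsilon}$ regularity.

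We have $\nabla u(y)=-x$ when $y=-\nabla U(x)$. Hence $\nabla u\in L^q(\sigma)$ for all finite $q$. Since small negative powers of $\ell$ are integrable, H\"older's inequality gives $\nabla u\in L^q(P,dy)$ for all finite $q$. We conclude by Morrey's inequality. Finally, $-u(0)\le U\le-\min u$.
\end{proof}

An integrable log-concave function decays exponentially. So the lemma applies to any solution of \eqref{RMA}, with $\psi=U+a\cdot x$.

\begin{lemma}\label{unique}
Problem \eqref{RMA} has at most one smooth convex solution.
\end{lemma}

\begin{proof}
Let $U_0,U_1$ be solutions, with transforms $u_0,u_1$. The function
\[U_s(x):=\max_{y\in P}\big(-x\cdot y-(1-s)u_0(y)-su_1(y)\big)\]
is convex in $(s,x)$. By Pr\'ekopa's theorem, $G(s):=-\log\int_\Sigma e^{-U_s-a\cdot x}dx$ is convex on $[0,1]$. At $s=0$ and $s=1$ we have $\partial_sU_s=(u_0-u_1)(-\nabla U_s)$. Thus
\[G'(0)=\int_P(u_0-u_1)\,d\sigma=G'(1),\]
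and $G$ is affine. By the equality case of the Pr\'ekopa-Leindler inequality \cite{Dub}, the probability densities $\mathbf 1_\Sigma e^{-U_j-a\cdot x}$, $j=0,1$, are translates of each other. The only translation preserving $\Sigma$ is the identity, so $U_0=U_1$.
\end{proof}

For $U$ as in Lemma \ref{OT}, we identify $\Sigma$ with $P^\circ$ by $y=-\nabla U$. Then $g=\frac12\sum u_{jk}dy_jdy_k$. Let $o$ be the center of $P$, and write $p_\varepsilon:=p+\varepsilon(o-p)$.

\begin{lemma}\label{holder}
The identification of $P^\circ$ with $\Sigma$ extends to a continuous surjection $P\to\widehat\Sigma$. The Hausdorff dimension of $\widehat\Sigma$ is $r$.
\end{lemma}

\begin{proof}
The Cauchy-Schwarz inequality on the segment $[p,q]\subset P^\circ$ gives
\begin{equation}\label{CS}
d_g(p,q)^2\le\tfrac12(\nabla u(p)-\nabla u(q))\cdot(p-q).
\end{equation}
As $u$ is convex and $\gamma$-H\"older, $|\nabla u(p_\varepsilon)|\le C\varepsilon^{\gamma-1}$. Hence $d_g(p_\varepsilon,p_{\varepsilon/2})\le C\varepsilon^{\gamma/2}$, and $d_g(p_\varepsilon,q_\varepsilon)\le C\varepsilon^{\gamma/2}$ if $|p-q|\le\varepsilon$. Summing a geometric series, we get $d_g(p,q)\le C|p-q|^{\gamma/2}$. This proves the first assertion.

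The points $p_\varepsilon$ form a $C\varepsilon^{\gamma/2}$-dense subset of $\widehat\Sigma$. By \eqref{CS}, the inverse of $p\mapsto p+\nabla u(p)$ is Lipschitz with values in $(\Sigma,g)$. So $\widehat\Sigma$ is covered by $C(\varepsilon^{\gamma-1}/\varepsilon^{\gamma/2})^r$ balls of radius $C\varepsilon^{\gamma/2}$. Letting $\gamma\to1$, we see that its dimension is at most $r$. The opposite inequality is clear.
\end{proof}

\section{Convergence of potentials and of metrics}\label{sec-conv}

We call a bounded convex function $W$ on $\Sigma$ \emph{admissible} if $-\nabla W\in P$ almost everywhere. Then $W\circ x$ extends to a bounded $\beta\theta$-psh function, and we put $\omega_W:=\beta\theta+\ddc(W\circ x)$. If $W$ is $C^2$, then
\[\omega_W=\beta\,\ell(-\nabla W)\,\theta+\sum W_{jk}\,i\partial x_j\wedge\bar\partial x_k\quad\text{on }X\setminus D.\]
Assume moreover that $D^2W>0$ and $\ell(-\nabla W)>0$. Let $K\subset\Sigma$ be compact. On $\{x\in K\}\simeq K\times N$, the errors in \eqref{vol} are $O(e^{-c/\beta})$. So, uniformly on this set,
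\begin{equation}\label{model}
\frac{\omega_W^n}{\beta^nV}=(1+o(1))\frac{n!}{(n-r)!}\,\ell(-\nabla W)^{n-r}\det D^2W\;\lambda_\beta .
\end{equation}
Up to a factor $1+o(1)$, the Riemannian metric of $\omega_W$ is there the orthogonal sum of $\frac12\sum W_{jk}dx_jdx_k$ and of a metric along $N$ of size $O(\beta)$.

For functions $f_\beta$ on $X$ and $f$ on $\Sigma$, we write $f_\beta\rightsquigarrow f$ if
\[\int_{\{x\in K\}}|f_\beta-f\circ x|\,d\lambda_\beta\to0\quad\text{for every compact }K\subset\Sigma.\]

\begin{lemma}\label{lip}
Let $U$ be as in Lemma \ref{OT} and let $L\ge0$. Let $f_\beta$ be uniformly bounded, locally Lipschitz functions on $X\setminus D$ with $(|df_\beta|_{\omega_U}-L)_+\rightsquigarrow0$. Then along a subsequence $f_\beta\rightsquigarrow f$, where $f$ is $L$-Lipschitz on $(\Sigma,g)$.
\end{lemma}

\begin{proof}
Let $\bar f_\beta$ be the mean of $f_\beta$ over $N$. The Poincar\'e inequality on $N$ shows that $f_\beta-\bar f_\beta$ is $O(\sqrt\beta)$ in $L^1(K\times N)$. Also $(|d\bar f_\beta|_g-L)_+\to0$ in $L^1(K)$. We conclude by Rellich's theorem.
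\end{proof}

\begin{proposition}\label{pot}
Problem \eqref{RMA} has a smooth solution $U$. As $\beta\to0$, we have $\varphi_\beta\rightsquigarrow U$ and
\[\|\varphi_\beta-U\circ x\|_{L^2(\mu_\beta)}\to0,\qquad\|\mu_\beta-e^{-U\circ x-a\cdot x}\lambda_\beta\|\to0,\]
where the last norm is the total variation.
\end{proposition}

\begin{proof}
By Theorem \ref{skoda} (i) and \eqref{tight}, any sequence $\beta\to0$ has a subsequence along which $M_\beta$ converges locally uniformly on $\overline\Sigma$ to a Lipschitz function $M$. We have $e^{-M_\beta(\xi)-a\cdot\xi}\le Ce^{-2\delta|\xi|}$. By \eqref{global}, the function $h:=M_\beta\circ x-\varphi_\beta\ge0$ satisfies
\[\int_X(e^{2h}-1)e^{-\delta|x|}d\lambda_\beta\le C\beta .\]
It follows that the three convergences in the statement hold with $M$ in place of $U$. In particular, $e^{-M-a\cdot x}dx$ is a probability measure on $\Sigma$.

Let $U$ be given by Lemma \ref{OT} for this measure. By \eqref{model}, the difference of the probability measures $\omega_U^n/(\beta^nV)$ and $\mu_\beta$ tends to $0$ in total variation. Put $w:=\varphi_\beta-U\circ x$. Integration by parts for bounded potentials gives
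\[\int_X\frac{i\partial w\wedge\bar\partial w}{1+w^2}\wedge\sum_{j=0}^{n-1}\omega_\beta^j\wedge\omega_U^{n-1-j}=\int_X\arctan w\,(\omega_U^n-\omega_\beta^n)=o(\beta^n).\]
Keeping only the term $j=0$, we get $|d\arctan w|_{\omega_U}\rightsquigarrow0$. By Lemma \ref{lip} with $L=0$, the function $M-U$ is constant. We can thus take $U=M$. Then $U$ solves \eqref{RMA}, and it is smooth by Schauder estimates. By Lemma \ref{unique}, it does not depend on the subsequence.
\end{proof}

This completes the proof of Theorem \ref{main} (i).

\begin{proof}[Proof of Theorem \ref{tensor}]
Let $\chi\ge0$ be smooth with compact support in $\Sigma$. We have $|\ddc(\chi\circ x)|_{\omega_U}\le C$, so
\[\int_X(\chi\circ x)(\omega_\beta-\omega_U)\wedge\omega_U^{n-1}=\int_X(\varphi_\beta-U\circ x)\,\ddc(\chi\circ x)\wedge\omega_U^{n-1}=o(\beta^n).\]
Let $\kappa_1,\dots,\kappa_n$ be the eigenvalues of $\omega_\beta$ with respect to $\omega_U$. By \eqref{CMA} and \eqref{model},
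\[\sum\log\kappa_j=U\circ x-\varphi_\beta+o(1)\rightsquigarrow0.\]
Hence the non-negative function $\sum(\kappa_j-1-\log\kappa_j)$ satisfies $\sum(\kappa_j-1-\log\kappa_j)\rightsquigarrow0$. This implies $\kappa_j\rightsquigarrow1$ for all $j$.
\end{proof}

\section{Superharmonic functions on limit spaces}

Each $(X,d_\beta,\mu_\beta)$ is an $\mathrm{RCD}(1,2n)$ space \cite{dBS}. So every sequence $\beta\to0$ has a subsequence converging to a compact $\mathrm{RCD}(1,2n)$ space $(Z,d,\mu)$. We fix such a subsequence and realize the convergence in a compact metric space $\mathcal Z$. Let $H_s$ denote the heat semigroup. We will use the following known facts \cite{AGS,GMS,AH,JLZ}.
\begin{itemize}
\item[(a)] We have $\mu(B(z,kR))\le k^{2n}\mu(B(z,R))$ for $k\ge1$, and the heat kernel has two-sided Gaussian bounds.
\item[(b)] A sequence $F_\beta$ bounded in $W^{1,2}$ has a subsequence converging strongly in $L^2$ to some $F\in W^{1,2}(Z)$. For continuous $\eta\ge0$ on $\mathcal Z$, we have $\int\eta|\nabla F|d\mu\le\liminf\int\eta|\nabla F_\beta|d\mu_\beta$.
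\item[(c)] The heat semigroups preserve strong $L^2$ convergence.
\item[(d)] A function $F\in W^{1,2}(Z)$ with $|\nabla F|\le1$ has a $1$-Lipschitz representative.
\end{itemize}

\begin{lemma}\label{iota}
After passing to a subsequence, there is a $1$-Lipschitz surjection $\iota:\widehat\Sigma\to Z$ with $\iota_*\rho=\mu$, such that composition with $\iota$ identifies $L^2(Z,\mu)$ with $L^2(\Sigma,\rho)$. Under this identification:
\begin{itemize}
\item[(i)] if $f$ is bounded and continuous on $\Sigma$, then $f\circ x\to f$ strongly in $L^2$;
\item[(ii)] if $f$ is Lipschitz with compact support in $\Sigma$, then $f\in W^{1,2}(Z)$ and $|\nabla f|\le|df|_g$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $w$ range over a countable dense subset of $\mathcal Z$. By Theorem \ref{tensor} and Lemma \ref{lip}, we can assume that $d(w,\cdot)\rightsquigarrow f_w$, with $f_w$ a $1$-Lipschitz function on $(\Sigma,g)$. We can also assume that $(\mathrm{id},x)_*\mu_\beta$ converges to a measure on $Z\times\Sigma$. Its marginals are $\mu$ and $\rho$. On its support we have $d(w,z)=f_w(\xi)$ for all $w$. So the support is the graph of a $1$-Lipschitz map $\iota:\Sigma\to Z$, and $\iota_*\rho=\mu$. The extension of $\iota$ to the compact space $\widehat\Sigma$ is onto.

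Let $f\in C_c^\infty(\Sigma)$. Since $i\partial(f\circ x)\wedge\bar\partial(f\circ x)\le C\omega_U$, we have
\[\int_X|d(f\circ x)|^2_{\omega_\beta}d\mu_\beta\le C\beta^{-n}\int_X\omega_U\wedge\omega_\beta^{n-1}\le C .\]
By (b), a subsequence of $f\circ x$ converges strongly to some $F\in W^{1,2}(Z)$. The function $F\circ\iota$ is the orthogonal projection of $f$ to $\iota^*L^2(Z)$, and it has the same norm as $f$. So $F\circ\iota=f$. This gives the identification and (i).

By Theorem \ref{tensor}, $|d(f\circ x)|_{\omega_\beta}-|df|_g\circ x$ tends to $0$ in measure. It is bounded in $L^2(\mu_\beta)$, so it tends to $0$ in $L^1(\mu_\beta)$. Now (b) gives (ii) for smooth $f$, and the Lipschitz case follows by approximation.
\end{proof}

For $p\in P$ and $q=-\nabla U(\xi)\in P^\circ$, we define
\[b_p(q):=u(p)-u(q)-\nabla u(q)\cdot(p-q)=U(\xi)+\xi\cdot p+u(p)\ge0 .\]
By Lemma \ref{iota}, we can regard $b_p$ and $y_j=-U_j$ as functions defined almost everywhere on $Z$. The next result holds on the whole of $Z$, and it replaces boundary estimates.

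\begin{proposition}\label{super}
Let $F=\min(b_p,1)$ with $p\in P$, or let $F=y_j$. Then
\begin{equation}\label{heat}
H_sF\le F+2ns\quad\text{for all } s>0.
\end{equation}
\end{proposition}

\begin{proof}
Let $W$ be admissible. The function $F_\beta:=\varphi_\beta-W\circ x$ is a difference of bounded $\beta\theta$-psh functions, so it has finite energy. On $X\setminus D$,
\[\Delta F_\beta=2(n-\tr_{\omega_\beta}\omega_W)\le2n .\]
As $D$ has zero capacity, an upper bound for $\Delta F_\beta$ by a bounded function on $X\setminus D$ holds weakly on $X$. By Proposition \ref{pot} and Lemma \ref{iota}, $F_\beta\to U-W$ strongly in $L^2$. So (c) shows that $U-W$ satisfies \eqref{heat}. The choice $W(\xi)=\max(U(\xi)-1,-\xi\cdot p-u(p))$ gives the first case.

Now take $W=U(\cdot+\tau e_j)$ with $\tau>0$, and put $\psi:=U+a\cdot x$. By \eqref{model} and Proposition \ref{pot}, the ratio $\omega_W^n/\omega_\beta^n$ converges in measure to $e^{\psi-\psi(\cdot+\tau e_j)}$. This limit is at least $e^{-\tau}$, because $\partial_j\psi\le1$. The AM-GM inequality gives $\Delta F_\beta\le2\tau+h_\beta$, where $0\le h_\beta\le2n$ and $\int h_\beta\,d\mu_\beta\to0$. Therefore
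\[H_s(U-W)\le U-W+2\tau s.\]
We divide by $\tau$ and let $\tau\to0$.
\end{proof}

\begin{corollary}\label{cons}
Let $F$ be as in Proposition \ref{super} and let $z\in Z$. Denote by $m_R$ the mean over $B(z,R)$.
\begin{itemize}
\item[(i)] $F\in W^{1,2}(Z)$.
\item[(ii)] $m_R(F)\le C(\operatorname{ess\,inf}_{B(z,R)}F+R^2)$, with $C$ depending only on $n$.
\item[(iii)] There is a number $F^*(z)$ such that $m_R(|F-F^*(z)|)\to0$ as $R\to0$.
\end{itemize}
\end{corollary}

\begin{proof}
We have $0\le F\le1$, and $F-H_sF$ has mean zero. Hence \eqref{heat} gives $s^{-1}\int F(F-H_sF)d\mu\le4n$, which proves (i). The Gaussian lower bound gives $H_{R^2}F\ge c\,m_R(F)$ on $B(z,R)$, which proves (ii).

As $s$ decreases to $0$, the continuous functions $H_sF-2ns$ increase to a lower semicontinuous representative $F^*$ of $F$. Thus
\[H_s|F-F^*(z)|(z)=H_sF(z)-F^*(z)+2H_s(F^*(z)-F)_+(z)\to0 .\]
Using the Gaussian lower bound again, we get (iii).
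\end{proof}

\section{Identification of the limit}

We first rule out shortcuts.

\begin{proposition}\label{isom}
The map $\iota$ is an isometry.
\end{proposition}

\begin{proof}
Let $f$ be a $1$-Lipschitz function on $(\Sigma,g)$. We claim that $f\in W^{1,2}(Z)$. Granting this, Lemma \ref{iota} (ii) and the locality of the gradient give $|\nabla f|\le1$. By (d), $f$ is then the pull-back of a $1$-Lipschitz function on $Z$. Taking for $f$ the distance to a point proves the proposition.

Regard $f$ as a function of $y\in P^\circ$ and put $f_\varepsilon(y):=f(y_\varepsilon)$ for $\varepsilon<1/2$. This function is Lipschitz on $P$ for the Euclidean distance. So $f_\varepsilon\in W^{1,2}(Z)$, by Corollary \ref{cons} (i) applied to the $y_j$. Consider the bounded vector field
\[\Phi(x):=-\nabla u\big(y(x)_\varepsilon\big)\quad\text{on }\Sigma .\]
Its components are positive. Since $df\otimes df\le\frac12D^2u$, we have almost everywhere
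\[|\nabla f_\varepsilon|^2\le|df_\varepsilon|^2_g\le(1-\varepsilon)^2\sum u_{jk}(y_\varepsilon)U_{jk}(x)\le\operatorname{div}\Phi .\]
Integrate against $\rho=e^{-\psi}dx$ over cubes exhausting $\Sigma$. The boundary terms on the faces near $\partial\Sigma$ are negative. Those on the other faces tend to $0$, because $e^{-\psi}$ decays exponentially. Hence
\[\int_Z|\nabla f_\varepsilon|^2d\mu\le\int_\Sigma\Phi\cdot\nabla\psi\,d\rho\le C\int_P|\nabla u(y_\varepsilon)|\,dy\le C\int_P|\nabla u|\,dy .\]
This bound is finite and independent of $\varepsilon$. Since $f_\varepsilon\to f$ in $L^2$, the claim follows.
\end{proof}

Let $\pi:P\to Z$ be the continuous surjection given by Lemmas \ref{holder} and \ref{iota}. It satisfies $\pi_*\sigma=\mu$. Fix $z\in Z$. Let $A_R:=\pi^{-1}(B(z,R))$ and let $S_R$ be the interior of its convex hull. As $\ell$ is affine and non-negative, the supremum of $\ell^{n-r}$ on $S_R$ is at most $C$ times its mean. So, for Borel sets $G\subset S_R$,
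\begin{equation}\label{weight}
\frac{\sigma(G)}{\sigma(S_R)}\le C\,\frac{\mathrm{Leb}(G)}{\mathrm{Leb}(S_R)} .
\end{equation}

\begin{lemma}\label{flat}
For $R$ small, $u$ differs from an affine function by at most $CR^2$ on $S_R$.
\end{lemma}

\begin{proof}
Let $p\in A_R$. For small $\varepsilon$ we have $p_\varepsilon\in A_R\cap P^\circ$. By convexity,
\[b_p(p_\varepsilon)\le u(p)-2u(p_\varepsilon)+u(p_{2\varepsilon})\to0\quad\text{as }\varepsilon\to0.\]
So the essential infimum of $b_p$ on $A_R$ is $0$. Corollary \ref{cons} (ii) gives $m_R(\min(b_p,1))\le CR^2$.

It follows that for any $r+2$ points $p_k\in A_R$ there is $q\in P^\circ$ with $b_{p_k}(q)\le CR^2$ for all $k$. If $p=\sum c_kp_k$ is a convex combination, then
\[\sum c_ku(p_k)-u(p)=\sum c_kb_{p_k}(q)-b_p(q)\le CR^2 .\]
By Carath\'eodory's theorem, the concave envelope $\hat u$ of $u|_{A_R}$ satisfies $u\le\hat u\le u+CR^2$ on $S_R$. Any affine function lying between the concave function $\hat u-CR^2$ and the convex function $u$ has the desired property.
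\end{proof}

\begin{lemma}\label{hull}
For $R$ small, we have $\sigma(S_R)\le C\sigma(A_R)$.
\end{lemma}

\begin{proof}
The function $f:=d(z,\pi(\cdot))$ satisfies $df\otimes df\le\frac12D^2u$ on $P^\circ$. By John's lemma, there are affine coordinates in which $S_R$ lies between the Euclidean balls of radii $1$ and $r$ centered at $0$. Let $B$ be a Euclidean ball of radius $s$ with $2B\subset S_R$. By Lemma \ref{flat}, the mean of the Euclidean Laplacian of $u$ over $B$ is at most $CR^2/s^2$. So the mean oscillation of $f$ on $B$ is at most $CR$.

A point at distance $s$ from $\partial S_R$ is joined to $0$ by a chain of $O(1+|\log s|)$ such balls. The John-Nirenberg inequality and \eqref{weight} therefore give a number $f_0$ such that
\begin{equation}\label{JN}
\sigma\big(S_R\cap\{|f-f_0|>kR\}\big)\le Ce^{-ck}\sigma(S_R)\quad\text{for all }k>0 .
\end{equation}
Put $\Lambda:=\sigma(S_R)/\sigma(A_R)\ge1$. Since $f<R$ on $A_R$, \eqref{JN} implies $f_0\le CR(1+\log\Lambda)$. It also implies that $f\le f_0+CR$ on at least half of $S_R$ for the measure $\sigma$. By (a), we obtain
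\[\sigma(S_R)\le2\mu\big(B(z,CR(1+\log\Lambda))\big)\le C(1+\log\Lambda)^{2n}\sigma(A_R).\]
Thus $\Lambda\le C(1+\log\Lambda)^{2n}$, and $\Lambda$ is bounded.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
By Proposition \ref{isom}, every subsequential limit is $(\widehat\Sigma,d_g,\rho)$. This proves (ii). In view of Corollary \ref{exist} and Lemma \ref{holder}, it remains to show that $\pi$ is injective.

Suppose that $\pi^{-1}(z)$ contains two points whose $j$-th coordinates differ by $w>0$. Then the convex set $S_R$ has width at least $w$ in the direction $y_j$, for every $R$. Let $y_j^*(z)$ be given by Corollary \ref{cons} (iii). The slab $G:=\{|y_j-y_j^*(z)|\le\eta\}$ contains at most a fraction $C\eta/w$ of the Lebesgue measure of $S_R$. By \eqref{weight} and Lemma \ref{hull},
\[\sigma(A_R\cap G)\le\frac{C\eta}{w}\,\sigma(A_R).\]
Fix $\eta$ with $C\eta/w\le1/2$. Then $m_R(|y_j-y_j^*(z)|)\ge\eta/2$ for all small $R$, which contradicts Corollary \ref{cons} (iii). So $\pi$ is a continuous bijection between compact spaces, hence a homeomorphism.
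\end{proof}

\end{document}
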